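\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem \ref{thm:markov}}
\newtheorem*{thmB}{Proposition \ref{prop:restr}}
\newtheorem*{thmC}{Theorem \ref{thm:mass}}
\newtheorem*{thmD}{Theorem \ref{thm:main}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\H{\mathbb{H}}
\def\Sp{\mathbb{S}}
\def\RP{\mathbb{RP}^2}
\def\m{\mathbf{m}}
\def\n{\mathbf{n}}
\def\ind{\mathbf{1}}
\def\g{\gamma}
\def\s{\sigma}
\def\k{\kappa}
\def\e{\varepsilon}
\def\z{\zeta}
\def\te{\tilde\eta}
\def\sm{\setminus}
\def\db{\bar\partial}
\def\Gr{\mathcal{G}}
\def\SLE{\mathrm{SLE}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
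\DeclareMathOperator{\Tr}{Tr}

\title{The classification of Malliavin--Kontsevich--Suhov loop measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kontsevich and Suhov conjectured that in each central charge $c\leq 1$ there is an essentially unique conformally covariant way to put measures on the simple loops of conformal surfaces, orientable or not. For Riemann surfaces, this is now known by work of Zhan and of Baverez and Jego. We complete the classification. If $c>1$, no such measure exists. If $c\leq 1$, there is exactly one on one-sided loops, up to a constant, and it has finite mass on the projective plane. Nothing is assumed beyond local finiteness. Both results come from the fact that conformal covariance forces a Markov property: given an arc of the loop, the rest is a chordal SLE.
\end{abstract}

\tableofcontents

\section{Introduction}

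The aim of this paper is to find all locally conformally covariant measures on simple loops. Such an object gives each conformal surface a locally finite measure on its simple loops. The measure on a subsurface is obtained from the ambient one through an explicit density, which depends on a real parameter $c$, the central charge. A measure of this kind is called $c$-lcc; definitions are in Section \ref{sec:def}. As in the original formulation of Kontsevich and Suhov \cite{KS}, surfaces need not be orientable. A simple loop is then \emph{two-sided} if it has an annular neighborhood, and \emph{one-sided} if it has a neighborhood which is a M\"obius strip.

\begin{thm}\label{thm:main}
Let $c$ be a real number.
\begin{enumerate}
\item[(i)] If $c>1$, every $c$-lcc loop measure is zero. This remains true if one only considers Riemann surfaces and holomorphic embeddings.
\item[(ii)] If $c\leq 1$, there are non-zero $c$-lcc loop measures $\lambda^{1}$ and $\lambda^{2}$, carried by one-sided and by two-sided loops respectively. Every $c$-lcc loop measure equals $p_1\lambda^{1}+p_2\lambda^{2}$ for some constants $p_1,p_2\geq0$.
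\end{enumerate}
\end{thm}

On Riemann surfaces, existence was proved by Werner for $c=0$ \cite{We}, by Benoist and Dub\'edat for $c=-2$ \cite{BD}, by Kemppainen and Werner for $0<c\leq1$ \cite{KW}, and by Zhan for all $c\leq1$ \cite{Zh3}. Uniqueness is due to Werner for $c=0$ and to Baverez and Jego for all $c\leq 1$ \cite{BJ1}. Cai and Gao found other proofs for $0<c\leq 1$ \cite{CG1,CG2}. The existence and uniqueness of $\lambda^2$ are thus known. We use the former as an input, and our argument reproves the latter.

To our knowledge, statement (i) is new, and so are the existence and the uniqueness of $\lambda^1$, for every value of $c$. The one-sided case is the part of Conjecture 1 of \cite{KS} that is reduced there to M\"obius strips. Note that the covariance relation never compares loops of the two kinds. Uniqueness up to one constant therefore holds for each kind separately, and not for the two together.

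Each annulus and each M\"obius strip embeds in the projective plane $\RP$, and we will work on this surface. We mark an arc $\g$ of the loop, using Loewner capacity at both of its ends (Section \ref{sec:marks}). We call $\g$ the past, and the complementary arc $\eta$ the future. This turns a $c$-lcc measure into a measure $\m$ on pairs $(\g,\eta)$. Let $\mu^\k_\g$ be the $\SLE_\k$ measure in $\RP\sm\g$, defined by restriction as in \cite{La2}.

\begin{thmA}
Suppose that $\m$ is not zero. Then $c=(6-\k)(3\k-8)/2\k$ for some $\k\in(0,4]$, and $\m=\Pi(d\g)\,\mu^\k_\g(d\eta)$ for a $\s$-finite measure $\Pi$ on arcs.
\end{thmA}

This gives (i). The difficulty in proving it is that covariance only concerns maps that are conformal near the whole loop, and such a map cannot move the future while fixing the past. To get around this, we write the infinitesimal form of covariance (a Ward identity) in a coordinate that uniformizes $\RP\sm\g$. It then splits into two terms. The first is holomorphic across the future, and the second is real along the past. By Schwarz reflection, their common value can only be singular at the two ends of $\g$. This has the following consequence.

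\begin{thmB}
Given the past, the future satisfies chordal conformal restriction with central charge $c$, and with boundary exponents that depend only on the past.
\end{thmB}

In particular, the future is covariant under dilations, at almost every time of a Loewner exploration. We deduce that its driving function has exchangeable increments, and then that it is a Brownian motion. This is a variant of Schramm's principle \cite{Sc}. It does not require the conditional measures to be finite, which we do not know beforehand.

It remains to understand the measure $\Pi$. It turns out to be an explicit reweighting of whole-plane $\SLE_\k(\k+2)$, and to be the same for loops of both kinds. This gives uniqueness. It also gives existence: we take $\Pi$ from Zhan's measure, and close up the arc through the cross-cap. The resulting measure is locally finite because of the following stronger fact.

\begin{thmC}
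For $c\leq1$ and $\e>0$, the loops of diameter at least $\e$ in $\RP$ have finite mass. In particular, the total mass of one-sided loops in $\RP$ is finite.
\end{thmC}

Ward identities were derived from conformal restriction in \cite{FW,DRC}, and for loop measures in \cite{CP,BJ1,GQW}. The shift from $c$ to $c-26$ that occurs when the coordinate depends on the curve was found for conformal weldings in \cite{BJ2,FS}. The uniqueness of chordal restriction probability measures for $c\leq1$ is proved in \cite{LSW,CG1,Cai,Xie}; we do not use it. The process $\SLE_\k(\k+2)$ describes the tip of an SLE curve in \cite{Zh2}, and rooted loop measures are characterized by their Markov property in \cite{Zh3}. Our bound on partition functions adapts one that Lawler gave for annuli \cite{La2}.

Section \ref{sec:back} sets up notation and collects the facts we need on Brownian loops and SLE. Section \ref{sec:fin} contains an a priori finiteness statement for marked loops. Theorem \ref{thm:markov} is proved in Section \ref{sec:future}. In Section \ref{sec:loop} we identify $\Pi$, construct the one-sided measure, and prove Theorem \ref{thm:main}.

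\section{Background}\label{sec:back}

\subsection{Covariant loop measures}\label{sec:def}

\subsubsection{Bands}

A \emph{conformal surface} is a surface with a conformal class of metrics. A \emph{band} is either an annulus of finite modulus, or a M\"obius strip whose orientation cover is such an annulus. A \emph{core loop} of a band is a simple loop that generates its fundamental group. Every simple loop is a core loop of an embedded band. Loops are seen as compact sets, with the Hausdorff topology. A measure is \emph{locally finite} if every point has a neighborhood of finite measure.

For an orientable surface $D$, let $\Lambda_D(K,A)$ be the mass of the Brownian loops in $D$ that meet both $K$ and $A$ \cite{LW}. If $D$ is not orientable, let $\Lambda_D(K,A)$ be half of the corresponding mass for the preimages of $K$ and $A$ in the orientation cover.

A \emph{$c$-lcc loop measure} is a collection of locally finite measures on the simple loops of all conformal surfaces, with values in the $c$-th power of the determinant line bundle, which is compatible with conformal embeddings (\cite{KS}, Definition 2.1). We trivialize this bundle as in \cite{BD}, Section 5.2, but with the square root of the Dirichlet $\z$-determinant of the orientation cover. The transition function between two bands is a ratio of four determinants, whose logarithm is a mass of Brownian loops (\cite{Du1}, Proposition 2.1; see also \cite{BD}, Sections 2.4 and 2.5). On core loops, compatibility then takes the following form, which is the only one we use.

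\begin{defn}\label{def:family}
An \emph{annular family} of central charge $c$ assigns to each annulus $D$ a locally finite Borel measure $\nu_D$ on its core loops, so that
$$
\nu_{D'}(d\ell)=\ind_{\ell\subset D'}\,e^{\frac c2\Lambda_D(\ell,D\sm D')}\,\nu_D(d\ell)
$$
for each holomorphic embedding $D'\hookrightarrow D$ that sends core loops to core loops. A \emph{M\"obius family} is defined likewise, with M\"obius strips and conformal embeddings.
\end{defn}

\subsubsection{Reduction to the projective plane}

Let $\Sp$ be the Riemann sphere and $\s(z)=-1/\bar z$, so that $\RP=\Sp/\s$. We write $K^\s=K\cup\s K$. A map is \emph{equivariant} if it commutes with $\s$; rotations of the sphere are examples. A two-sided loop of $\RP$ lifts to two Jordan curves $\ell$, each disjoint from $\s\ell$. A one-sided loop lifts to a Jordan curve $\ell=\s\ell$. We work with these lifts.

For disjoint non-polar compact sets in $\Sp$, let $\Lambda^*(K,A)$ be the normalized loop mass of Field and Lawler \cite{FL}. It is M\"obius invariant. A difference $\Lambda^*(K,A)-\Lambda^*(K',A')$ is the (absolutely convergent) integral, for the Brownian loop measure, of the difference of the corresponding indicator functions.

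A family of either kind defines a $\s$-finite measure $\nu$ on the lifts of that kind, by
$$
\nu_D(d\ell)=e^{\frac c4\Lambda^*(\ell^\s,\Sp\sm D^\s)}\nu(d\ell)\quad\text{on core loops of }D .
$$
Here $D\subset\Sp$ is an annulus, which is either disjoint from $\s D$, or equal to $\s D$ and identified with its quotient. Let $\Psi$ be equivariant and univalent near $K^\s$. For a small $\s$-invariant open set $O\supset K^\s$, put
$$
\Omega(\Psi,K)=\tfrac12\left[\Lambda^*(K^\s,\Sp\sm O)-\Lambda^*(\Psi K^\s,\Sp\sm\Psi O)\right].
$$
This does not depend on $O$. The relation of Definition \ref{def:family} is equivalent to
\begin{equation}\label{eq:cov}
\nu(\Psi\, d\ell)=e^{\frac c2\Omega(\Psi,\ell)}\,\nu(d\ell),
\end{equation}
where the left-hand side is the pullback of $\nu$, on the core loops of an annulus where $\Psi$ is defined. In particular, $\nu$ is invariant under rotations.

\subsection{Variations of Brownian loop masses}

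Let $\Gr_D(z,z')\sim-\log|z-z'|$ be the Green function of $D$. If $K\subset\Sp$ is a finite union of non-trivial continua, we set, for $z\notin K$,
$$
s_K(z)=6\lim_{z'\to z}\left(-2\partial_z\partial_{z'}\Gr_{\Sp\sm K}(z,z')-(z-z')^{-2}\right).
$$
On a simply connected component of $\Sp\sm K$, this is the Schwarzian derivative of a uniformizing map. The following formulas are versions of the classical variation formula for determinants of Laplacians.

\begin{lem}\label{lem:var}
(a) Let $D$ be a domain with non-polar complement, and let $K$ and $A$ be closed sets at positive distance from each other. Consider a smooth family of metrics with Beltrami coefficients $t\mu+o(t)$. Assume that it is constant outside a compact subset of the interior of $A$, which may meet $\partial D$ only where $\partial D$ is smooth. Then
$$
\frac{d}{dt}\Big|_{t=0}\Lambda_D(K,A)=\frac4\pi\Re\int\mu(z)\,\partial_z\partial_{z'}(\Gr_D-\Gr_{D\sm K})|_{z'=z}\,d^2z .
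$$
(b) Let $\Psi_t$ be a smooth isotopy of $\Sp$ starting from the identity, with initial velocity $V$, and holomorphic near the closure of a neighborhood $O$ of $K$. Then
$$
\frac{d}{dt}\Big|_{t=0}\Lambda^*(\Psi_tK,\Sp\sm\Psi_tO)=\frac1{3\pi}\Re\int\db V\,s_K\,d^2z .
$$
\end{lem}

\begin{proof}
(a) We may assume that the metrics share their area form. Loops that avoid $A$ do not feel $t$. The increment of $\Lambda_D(K,A)$ is thus the integral, against $ds/s$, of the increment of $\Tr(e^{s\Delta_D}-e^{s\Delta_{D\sm K}})$. The $t$-derivative of this trace is $s\Tr\big(\dot\Delta(e^{s\Delta_D}-e^{s\Delta_{D\sm K}})\big)$. On the support of $\dot\Delta$, the difference of the heat kernels and its derivatives are exponentially small as $s\to0$ and as $s\to\infty$. We can therefore integrate in $s$, which replaces the heat kernels by $\Gr/2\pi$. The formula follows, since the Dirichlet form of $u$ has derivative $-8\Re\int\mu(\partial u)^2$.

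(b) Write $A=\Sp\sm O$. For $K\subset K'$, we have $\Lambda^*(K',A)-\Lambda^*(K,A)=\Lambda_{\Sp\sm K}(K',A)$. By (a), the difference between the two sides of the claimed formula is the same for $K$ and for $K'$. Going through $K\cup B$, we see that it is the same for $K$ and for any disc $B\subset O$, and this holds at each time of the isotopy. Now integrate in time and shrink $B$ to a point. The set $\Psi_tB$ is asymptotically round, so $s_{\Psi_tB}\to0$ on $\Psi_tA$. Moreover, $\Lambda^*(\Psi_tB,\Psi_tA)-\Lambda^*(B,A)\to0$. Indeed, by M\"obius invariance and monotonicity, this reduces to comparing $\Lambda^*(B,A')$ with $\Lambda^*(B,A)$ for sets $A'$ away from $B$. Among the loops that meet exactly one of $A$ and $A'$, those that meet $B$ have a mass going to $0$.
\end{proof}

\subsection{A reminder on SLE}\label{sec:sle}

A \emph{chord} is a simple curve that joins two given boundary points of a domain through its interior; in $\H$, these points are $0$ and $\infty$. Chordal $\SLE_\k$ is a chord if and only if $\k\leq4$ \cite{RS}. For $\k\in(0,4]$, set $h=(6-\k)/2\k$ and $c(\k)=(3\k-8)h$. The function $c(\k)$ is a bijection from $(0,4]$ to $(-\infty,1]$.

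Let $U$ be simply connected, with local coordinates at two boundary points $a$ and $b$. We denote by $H_U$ the boundary Poisson kernel, normalized to be $1$ for $\H$ with the coordinates $z$ and $-1/z$, and by $\SLE_U$ the law of $\SLE_\k$ from $a$ to $b$. We use the following facts, in which $c=c(\k)$.

\begin{itemize}
\item \emph{Restriction} \cite{LSW,LW}. If $U'\subset U$ agree near $a$ and $b$, then
\begin{equation}\label{eq:restr}
H_{U'}^h\,\SLE_{U'}(d\eta)=\ind_{\eta\subset U'}\,e^{\frac c2\Lambda_U(\eta,U\sm U')}H_U^h\,\SLE_U(d\eta).
\end{equation}
In particular, $\SLE_\k$ charges every neighborhood of every chord.
\item \emph{Change of domain} \cite{LSW,Du2}. On initial arcs $\alpha$ of the curve that stay in a subdomain $O$ agreeing with $U$ near $a$, the measure
\begin{equation}\label{eq:local}
(H_U/H_{U\sm\alpha})^{h}\,e^{\frac c2\Lambda_U(\alpha,U\sm O)}\,\SLE_U(d\alpha)
\end{equation}
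depends on $O$, but not on $U$ or $b$.
\item \emph{Reversibility} \cite{Zh1}. The reversal of $\SLE_\k$ from $a$ to $b$ is $\SLE_\k$ from $b$ to $a$.
\end{itemize}

For a simple arc $\g\subset\C$ oriented from $b$ to $a$, let $t(\g)$ be the logarithm of its capacity. Let $\theta(\g)/\pi$ be the harmonic measure of its left side, seen from $\infty$. We denote by $P_\g$ the law of $\SLE_\k$ from $a$ to $b$ in $\Sp\sm\g$. When $\g$ is extended by this curve, $d\theta=\frac{\k-4}4\cot\theta\,dt+\frac{\sqrt\k}2dB$ (see \cite{SW}). By It\^o's formula,
\begin{equation}\label{eq:mart}
e^{2t}(\sin\theta_t)^{8/\k}\exp\Big(-\int^t\frac{ds}{\sin^2\theta_s}\Big)
\end{equation}
is a local martingale. Weighting by it gives the law $\hat P_\g$ of radial $\SLE_\k(\k+2)$, for which the drift of $\theta$ is $\frac{\k+4}4\cot\theta$. Under $\hat P_\g$, the process $\theta$ never reaches $0$ or $\pi$. After one unit of time, it lies in $[\pi/3,2\pi/3]$ with a probability that is bounded below uniformly in its starting point. Its stationary density is proportional to $(\sin\theta)^{2+8/\k}$. The pair formed by $\theta$ and the driving angle is uniformly ergodic, and its stationary version drives whole-plane $\SLE_\k(\k+2)$ (\cite{MS}, Section 2.1).

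\subsection{Marked loops}\label{sec:marks}

\subsubsection{The capacity measure on marks}

A \emph{mark} on a lifted loop $\ell$ is a non-trivial oriented subarc $\g$, going from $b$ to $a$, which is disjoint from $\s\g$. The marks of a given orientation form an open cylinder.

Suppose that $\infty\notin\g$. Moving one end of $\g$ defines the Stieltjes measures $d_at$ and $d_bt$. They have no atoms and have full support. If a hull grows at a boundary point, a conformal map multiplies its rate of capacity growth by the square of the derivative at that point (\cite{La1}, Section 4.6). Together with the Loewner equation, this shows that if $\g'$ extends $\g$ at $a$, then
\begin{equation}\label{eq:screen}
d_bt(\g')=\exp\Big(-\int_{t(\g)}^{t(\g')}\frac{ds}{\sin^2\theta_s}\Big)\,d_bt(\g),
\end{equation}
where $\theta_s$ refers to the intermediate arcs. The same holds with $a$ and $b$ exchanged. We can thus define
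$$
m_\ell(d\g)=\frac{d_at\;d_bt}{\sin^4\theta}.
$$
Locally, $m_\ell$ has a continuous positive density with respect to a product measure in $(b,a)$. By \eqref{eq:screen}, the measure $\sin^2\theta\,m_\ell$ is the mixed Stieltjes differential $-d_ad_bt$, both ends being moved outwards.

Let $g_\g:\Sp\sm\g\to\H$ be a conformal map sending $(a,b)$ to $(0,\infty)$. We always use $g_\g$ and $-1/g_\g$ as local coordinates at $a$ and $b$. Up to a constant, $m_\ell$ is the product of the half-plane capacity measures in these coordinates. It therefore does not depend on the position of $\infty$, and it is defined on all marks. It is invariant under reversal of the mark.

For $\Psi$ univalent near $\g$, let $J(\Psi,\g)$ be the product of its derivatives at $a$ and $b$, in the coordinates attached to $\g$ and $\Psi\g$. Then $m_{\Psi\ell}(\Psi\,d\g)=J^2m_\ell(d\g)$. For an isotopy as in Lemma \ref{lem:var}, the Ahlfors--Bers formula \cite{AB} gives
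\begin{equation}\label{eq:J}
\frac d{dt}\Big|_{t=0}\log J(\Psi_t,\g)=-\frac2\pi\Re\int\db V\,q_\g\,d^2z,\qquad q_\g=(g_\g'/g_\g)^2 .
\end{equation}

The \emph{marked measure} of a family is $\m=\nu(d\ell)\,m_\ell(d\g)$. It has two properties. The first is covariance: for $x=(\ell,\g)$,
\begin{equation}\label{eq:covm}
\m(\Psi\,dx)=e^{\frac c2\Omega(\Psi,\ell)}J(\Psi,\g)^2\,\m(dx).
\end{equation}
The second follows from \eqref{eq:screen}, and we call it the \emph{sliding identity}. On triples $(\ell,\g,\g')$, where $\g'$ extends $\g$ at $a$ and avoids $\infty$, we have
\begin{equation}\label{eq:slide}
\sin^4\theta'\;\m(d\ell,d\g')\,dt=\exp\Big(-\int_t^{t'}\frac{ds}{\sin^2\theta_s}\Big)\sin^4\theta\;\m(d\ell,d\g)\,dt' .
\end{equation}
Here $(t,\theta)$ and $(t',\theta')$ are the values for $\g$ and $\g'$.

\subsubsection{Past and future}

The \emph{future} $\eta$ of a marked loop is the component of $\ell^\s\sm\g^\s$ that starts at $a$. It ends at $b$ if $\ell$ is two-sided, and at $\s b$ otherwise. Marked loops come in three \emph{types}: one-sided, or two-sided with the disc bounded by the loop in $\RP$ lying to the left, or to the right. The \emph{past} is the arc $\g$ together with the type, which we omit from the notation.

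Let $\Sigma_\g=\RP\sm\g$, seen as a bordered M\"obius strip. The type determines the homotopy class of $\eta$ in $\Sigma_\g$. Indeed, a two-sided future is parallel to one side of $\g$, and a M\"obius strip has only one class of essential simple arcs with given distinct endpoints.

Let $w:\H\to\Sp\sm\g^\s$ be a holomorphic universal covering for which $\eta$ lifts to a chord $\te$ from $0$ to $\infty$. The deck group of $\H\to\Sigma_\g$ is generated by a glide reflection $\xi\mapsto\tau(\bar\xi)$, where $\tau$ is a real M\"obius map of negative determinant. Let $e$ be the first fixed point of $\tau$ met when going from $0$ in the positive direction along the real circle. We normalize $w$ so that $|e|=1$, and choose the generator so that $e$ is attracting. Then $w$ and $\tau$ depend only on the past.

Given the past, the possible futures correspond to the \emph{admissible} chords, namely those that are disjoint from their translates under the deck group. We use the spherical Hausdorff topology for chords, and locally uniform convergence for $w$.

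A \emph{channel} is a simply connected domain $U\subset\Sigma_\g$ that agrees with $\Sigma_\g$ near $a$ and $b$, and whose chords are in the prescribed homotopy class. We identify it with its lift to $\H$. Following \cite{La2}, we define $\mu_\g^\k$ by
\begin{equation}\label{eq:defmu}
\ind_{\eta\subset U}\,\mu^\k_\g(d\eta)=H_U^h\,e^{-\frac{c(\k)}2\Lambda_{\Sigma_\g}(\eta,\Sigma_\g\sm U)}\,\SLE_U(d\eta)
\end{equation}
for all channels $U$. This is consistent by \eqref{eq:restr}.

\section{Local finiteness}\label{sec:fin}

From now on, we fix an annular or a M\"obius family, of arbitrary central charge $c\in\R$. In this section we show that controlling the future is enough to get a finite mass, however wild the past may be.

\begin{prop}\label{prop:fin}
Let $\te_0$ be admissible for $\tau_0$. Then $(\te_0,\tau_0)$ has a neighborhood $\mathcal N$ such that $\m((\te,\tau)\in\mathcal N)<\infty$.
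\end{prop}

\begin{proof}
For $\tau$ near $\tau_0$, the maps $w$ are univalent on hyperbolic balls of a fixed radius, and the image of such a ball is disjoint from its antipode. By Koebe's theorem, they form a normal family. A limit $w_0$ is not constant, since it satisfies $w_0(\tau_0\bar\xi)=\s w_0(\xi)$. By Hurwitz's theorem, it induces an embedding in $\RP$ of the M\"obius strip $\Sigma_0$ associated with $\tau_0$. By compactness, we may restrict to maps $w$ in a small neighborhood $\mathcal W$ of one such limit.

\emph{The loops have finite mass.} By local finiteness, the core loops of some band have finite $\nu$-mass. Any band $D$ of smaller modulus embeds in this one. By \eqref{eq:cov}, the core loops contained in a compact subset of $D$ then have finite mass.

The complement of $\te_0$ in $\Sigma_0$ is a disc, or the union of a disc and a M\"obius strip. Take a large closed disc, respectively M\"obius strip, in each component, and remove their images under $w_0$ from $\RP$. What is left is a band $D$. Its modulus can be made as small as we wish, because the removed sets are large and approach a point of $w_0(\te_0)$ from both sides. If $\mathcal W$ and $\mathcal N$ are small, all the loops under consideration are core loops in a compact subset of $D$.

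\emph{The marks have bounded mass.} Fix a loop $\ell$, and let $E$ be the set of its marks of a given orientation with $w\in\mathcal W$ and $(\te,\tau)\in\mathcal N$. We place $\infty$ at a point of $w_0(\H)$. On $E$, the quantity $t$ stays in a fixed compact interval, and $\theta$ stays away from $0$ and $\pi$.

Let $B\subset\H$ be the union of two small half-discs centered at $0$ and $\infty$. Take $\g,\g'\in E$, with covering maps $w$ and $w'$. As $w'$ is close to $w$, the arc $\g'$ avoids the image under $w$ of a large compact set, which contains $\te\sm B$. Hence $\g'\sm\g\subset w(B)$ in $\RP$. If $\g$ and $\g'$ were disjoint, a Brownian motion on $\RP$ started from $\infty$ would hit $\g'$ before $\g$ with probability less than $1/2$. The same would hold with the roles exchanged, which is absurd.

The marks in $E$ thus intersect pairwise. They also avoid a common point, in the middle of the future of one of them. We cut the loop there, and let $a^*$ be the supremum of their endpoints $a$. The extension of any $\g\in E$ up to $a^*$ is covered by other marks of $E$, so it stays in the closure of the image of the half-disc at $0$. Along this extension, $t$ remains bounded and $\theta$ remains away from $0$ and $\pi$. Write $\g_{b,a}$ for the mark with ends $b$ and $a$. By \eqref{eq:screen},
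$$
m_\ell(E)\leq C\int d_bt(\g_{b,a^*})\int_{\{a:\g_{b,a}\in E\}}d_at(\g_{b,a})\leq C',
$$
where $C'$ does not depend on $\ell$.
\end{proof}

We can therefore disintegrate $\m=\varpi(d\g)\,\mu_\g(d\te)$, where $\varpi$ is a finite measure on pasts, and $\mu_\g$ is a locally finite measure on admissible chords.

\section{The conditional law of the future}\label{sec:future}

\subsection{A Ward identity}

Fix a marked loop, with data $w_0$, $\tau_0$ and $\te_0$. Let $N\subset\Sp$ be a small neighborhood of the union of $\te_0$ and its complex conjugate. We take $N$ invariant under conjugation, meeting the real circle in two intervals around $0$ and $\infty$, and such that the sets $\tau_0^n\overline N$ are pairwise disjoint. Let $\mathcal W$ be a small neighborhood of $(w_0,\tau_0)$. By Proposition \ref{prop:fin}, the set $\{(w,\tau)\in\mathcal W,\ \te\subset N\}$ has finite measure. All estimates below are uniform on this set. After a rotation, we may assume that $\infty$ is the image under $w_0$ of a point away from the sets $\tau_0^n\overline N$.

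We use two classes of test functions.
\begin{itemize}
\item Functions $G$ of the past, supported in $\mathcal W$, which are smooth functions of $\tau$ and of finitely many values $w(\z_j)$. The points $\z_j\in\H$ are taken away from the sets $\tau_0^n\overline N$. By normality and analytic continuation, these functions generate the topology.
\item Functions $F=f(\mathcal E_1,\dots,\mathcal E_k)$ of the chord, with $f\in C_c^\infty(\R^k)$, supported on chords in a compact subset of $N$. Here $\mathcal E_j(\te)$ is the minimal Dirichlet energy, for some smooth metric on $\Sp$, of a function equal to $0$ on $\te$ and to $1$ on some smooth closed disc $A_j$. It tends to $\infty$ when $\te$ approaches $A_j$, and $F$ is zero if they meet.
\end{itemize}
The functions $F$ generate the Borel $\s$-algebra. Their class is stable under composition with diffeomorphisms, as long as the support condition is kept. Moving $\te$ along a smooth vector field $Y$ amounts to varying the metric. Hence $F$ has a derivative $YF$, which is real-linear in $Y$ and bounded by the $C^1$ norm of $Y$ on any given neighborhood of $\te$, up to a constant.

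For $z\in\C\sm\ell^\s$ and $\alpha\in\C$, consider the equivariant vector field
$$
V=\alpha v_z+\s_*(\alpha v_z),\qquad v_z(\cdot)=\frac1{\pi(\cdot-z)} .
$$
Its flow acts on marked loops. The derivative of a function $X$ along it is real-linear in $\alpha$, and we denote by $\nabla^zX$ the coefficient of $\alpha$ (as opposed to $\bar\alpha$). For $\xi\in\H$, we set $\nabla_\xi=w'(\xi)^2\nabla^{w(\xi)}$.

\begin{prop}\label{prop:ward}
Let $\xi\in N\cap\H$ be at positive distance from the chords on which $F\neq0$. Then
\begin{equation}\label{eq:ward}
\m\big[F\,(\nabla_\xi G+P(\xi)G)\big]=-\m\big[G\,(\nabla_\xi F+Q(\xi)F)\big],
\end{equation}
where the terms have the following properties.
\begin{enumerate}
\item[(a)] The function $P$ depends only on the past, and not on the choices made above. Both $P$ and $\nabla_\xi G$ are holomorphic in $N\cap\H$, and are $O((\Im\xi)^{-2})$. Moreover, $\xi^2\nabla_\xi G\to0$ as $\xi$ goes to $0$ or $\infty$ along the imaginary axis.
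\item[(b)] In the coordinate $\xi$, we have $Q=\frac c\pi\,\partial_\xi\partial_{\xi'}(\Gr_{\Sp\sm\ell^\s}-\Gr_{\Sp\sm\g^\s})|_{\xi'=\xi}$. Away from $\te$, both $Q$ and $\nabla_\xi F$ extend holomorphically across $N\cap\R$, and they are real there.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: a fixed pole.} Cut off $V$ near its poles, and differentiate \eqref{eq:covm} along its flow, using Lemma \ref{lem:var} (b), \eqref{eq:J} and Stokes' formula. We get
\begin{equation}\label{eq:ward0}
\m\Big[\nabla^zX-\Big(\frac c{12\pi}s_{\ell^\s}+\frac2\pi(q_\g+q_{\s\g})\Big)(z)\,X\Big]=0 .
\end{equation}
This holds if $X$ and its derivatives along these flows are bounded, and $X$ is supported on a set of finite measure on which $z$ stays away from $\ell^\s$.

\emph{Step 2: the action in the coordinate $\xi$.} Let $z=w(\xi)$ and $\beta=\alpha/w'(\xi)^2$. The flow lifts to normalized quasiconformal maps of $\H$. By \cite{AB}, the chord $\te$ moves along the vector field
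$$
Z(\z)=\beta\,k(\z,\xi)+\bar\beta\,k(\z,\bar\xi),\qquad
k(\z,\xi)=\frac1\pi\sum_{n\in\Z}\frac{\z(\z-e)\,(\tau^n)'(\xi)^2}{(\z-\tau^n\xi)\,\tau^n\xi\,(\tau^n\xi-e)} .
$$
The series converges geometrically. The past moves according to $\dot\tau=Z\circ\tau-\tau'Z$ and $\dot w=-w'E$, where $E=Z-(V\circ w)/w'$. Note that $\nabla_\xi$ is the coefficient of $\beta$.

It follows that $\nabla_\xi F$ is holomorphic in $\xi\in N$ away from $\te$ and its conjugate. As $Z$ is unchanged when $(\beta,\xi)$ is replaced by $(\bar\beta,\bar\xi)$, it is real for real $\xi$. Similarly, $\nabla_\xi G$ is holomorphic in $N\cap\H$, and it is $O(|w'(\xi)|^2+|\xi|^{-1}(1+|\xi|)^{-2})$. By Koebe's theorem, $|w'(\xi)|\Im\xi\leq C\operatorname{dist}(w(\xi),\g^\s)$. This proves the claims about $\nabla_\xi G$.

\emph{Step 3: a pole that depends on the past.} Let $\varphi$ be smooth, with compact support in $N\cap\H$ away from the chords on which $F\neq0$. Let $\varphi_w$ be its pushforward by $w$ as a Beltrami coefficient, so that $\varphi_w(w(\xi))=\varphi(\xi)w'(\xi)/\overline{w'(\xi)}$. Apply \eqref{eq:ward0} to $X=\varphi_w(z)FG$, and integrate over $z$. Since $\varphi_w\,d^2z=\varphi\,w'^2\,d^2\xi$, the only term that is not explicit is $FG\int\nabla^z\varphi_w(z)\,d^2z$.

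The poles at $\xi$ cancel in $E$. We can thus write $E(\z)=\beta E_1(\z,\xi)+\bar\beta E_2(\z,\bar\xi)$, where $E_1$ and $E_2$ are holomorphic in both arguments for $\z$ near $\xi$. The local inverse of $w$ varies by $E$. Read in the coordinate $\z$, the variation of $\varphi_w$ is therefore $E\,\partial\varphi+\bar E\,\db\varphi+(\overline{E'}-E')\varphi$. Taking the coefficient of $\beta$ at $\z=\xi$ gives
$$
\int\nabla^z\varphi_w(z)\,d^2z=\int\Big(E_1\partial\varphi-\varphi\,\partial_1E_1+\overline{E_2}\,\db\varphi+\varphi\,\overline{\partial_1E_2}\Big)d^2\xi .
$$
The last two terms add up to $\db\big(\varphi\,\overline{E_2(\xi,\bar\xi)}\big)$, which has zero integral. After an integration by parts, the first two give $\int\varphi\,p$, where $p(\xi)=-(2\partial_1+\partial_2)E_1(\xi,\xi)$. Now
$$
E_1(\z,\xi)=k(\z,\xi)-\frac{w'(\xi)^2}{\pi\,w'(\z)(w(\z)-w(\xi))} .
$$
A Taylor expansion shows that $p=-\frac{13}{6\pi}Sw+p_\tau$. Here $Sw$ is the Schwarzian derivative, and $p_\tau$ is obtained by applying $-(2\partial_1+\partial_2)$ to $k(\z,\xi)-1/\pi(\z-\xi)$. The function $p_\tau$ is holomorphic and $O(|\xi|^{-2})$ in $N\sm\{0,\infty\}$.

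\emph{Step 4: conclusion.} Split $s_{\ell^\s}$ as $s_{\g^\s}+(s_{\ell^\s}-s_{\g^\s})$. The second part yields $Q$. The difference of Green functions that defines $Q$ is harmonic in each variable, and vanishes when either variable is real. By reflection, $Q$ extends across $N\cap\R$ and is real there.

The Green function of $\Sp\sm\g^\s$ is the sum of that of $\H$ over the group generated by $\tau^2$. Hence
$$
w'(\xi)^2s_{\g^\s}(w(\xi))=-Sw(\xi)+6\sum_{n\neq0}\frac{(\tau^{2n})'(\xi)}{(\xi-\tau^{2n}\xi)^2}.
$$
As $\varphi$ is arbitrary, we obtain \eqref{eq:ward} with
$$
P=\frac{c-26}{12\pi}\,Sw-\frac2\pi\,w'^2\,(q_\g+q_{\s\g})\circ w+P_\tau ,
$$
where $P_\tau=O(|\xi|^{-2})$ depends only on $\tau$. The first term is $O((\Im\xi)^{-2})$ because $w$ is univalent on hyperbolic balls of fixed radius. The second one obeys the same bound, by the Schwarz--Pick lemma applied to $g_\g\circ w$ and $g_{\s\g}\circ w$.
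\end{proof}

\subsection{Separating the future from the past}

Let $\Theta_F(\xi)$ be the left-hand side of \eqref{eq:ward}. It is defined and holomorphic in all of $N\cap\H$, and $|\Theta_F(\xi)|\leq C\|F\|_\infty(\Im\xi)^{-2}$.

\begin{lem}\label{lem:refl}
The quadratic differential $\Theta_F\,d\xi^2$ extends by reflection to $N$, with at most double poles at $0$ and $\infty$. The coefficients of the double poles are $\frac1\pi\m[FG\,h_0]$ and $\frac1\pi\m[FG\,h_\infty]$. Here $h_0$ and $h_\infty$ are real functions of the past, which do not depend on $F$, $G$, $N$ or $\mathcal W$.
\end{lem}

\begin{proof}
Let $I=[x_1,x_2]\subset N\cap\R$ avoid $0$. Each chord is at positive distance from $I$. We can thus find cutoffs $\chi_n=f(\mathcal E(\te,A_n)/n)$ that converge boundedly to $1$, where the $A_n$ are shrinking neighborhoods of $I$. By Proposition \ref{prop:ward} (b), $\Theta_{F\chi_n}$ extends by reflection across $I$. It is bounded by $C|\Im\xi|^{-2}$, uniformly in $n$. Apply the maximum principle to $(\xi-x_1)^2(\xi-x_2)^2\Theta_{F\chi_n}$ on a rectangle with base $I$, symmetric about $\R$. This shows that these extensions are locally uniformly bounded near the interior of $I$. Their limit $\Theta_F$ therefore extends across it.

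The same argument, on rectangles of size comparable to their distance to $0$, improves the bound to $|\Theta_F(\xi)|\leq C|\xi|^{-2}$. The poles at $0$ and $\infty$ are thus of order at most two.

For $\xi=iy$ with $y$ small, the functions $\pi\Re(\xi^2P(\xi))$ of the past are bounded, locally uniformly in $\tau$. By a diagonal extraction, they have a weak-$*$ limit $h_0$ along a sequence $y\to0$. Since $\xi^2\nabla_\xi G\to0$ boundedly, the limit of $\xi^2\Theta_F(\xi)$, which is real, equals $\frac1\pi\m[FG\,h_0]$. The point $\infty$ is handled in the same way.
\end{proof}

For a channel $U$, let $\mu_{\g,U}$ be the image of $\ind_{\eta\subset U}\,e^{\frac c2\Lambda_{\Sigma_\g}(\eta,\Sigma_\g\sm U)}\mu_\g$ under a conformal map $(U,a,b)\to(\H,0,\infty)$. It is a locally finite measure on the chords of $\H$. Let $A$ be the half-disc of radius $1/2$ centered at $1$, and let $\Phi_A:\H\sm A\to\H$ be a conformal map fixing $0$ and $\infty$.

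\begin{prop}\label{prop:restr}
Set $\delta(\g)=h_0-h_\infty$. For almost every past and for every channel $U$, the measure $\mu=\mu_{\g,U}$ satisfies
\begin{equation}\label{eq:dil}
\mu[X(\lambda\eta)]=\lambda^{\delta(\g)}\mu[X]\qquad\text{for all }\lambda>0\text{ and }X\geq0 .
\end{equation}
Moreover, on the chords that avoid $A$,
\begin{equation}\label{eq:hull}
\mu(\Phi_A\,d\eta)=\Phi_A'(0)^{-h_0}\Phi_A'(\infty)^{-h_\infty}e^{\frac c2\Lambda_\H(\eta,A)}\mu(d\eta).
\end{equation}
Derivatives at $\infty$ are taken in the coordinate $-1/z$.
\end{prop}

\begin{proof}
For $\Phi$ conformal on a channel $O\supset\te$, with image a channel, set
$$
\omega(\Phi,\te)=\Lambda_{\Sigma_\g}(\te,\Sigma_\g\sm O)-\Lambda_{\Sigma_\g}(\Phi\te,\Sigma_\g\sm\Phi O).
$$
This does not depend on $O$, and it is additive under composition.

Let $Y$ be a smooth vector field supported in $N$, with $Y(\bar\xi)=\overline{Y(\xi)}$, vanishing at $0$ and $\infty$. Assume that it is holomorphic near the chords on which $F\neq0$. Multiply \eqref{eq:ward} by $\db Y$, integrate over $\H$, and take twice the real part. There are three terms.
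\begin{itemize}
\item By the Cauchy--Pompeiu formula, $\int_\C\db Y(\xi)\,k(\cdot,\xi)\,d^2\xi=\sum_n\tau^n_*Y$, which equals $Y$ on $N$. So $\nabla_\xi F$ contributes $YF$.
\item By Lemma \ref{lem:var} (a), $Q$ contributes $\frac c2\dot\omega_Y$, where $\dot\omega_Y$ is the derivative of $\omega$ along the flow of $Y$.
\item By Lemma \ref{lem:refl} and Stokes' formula, $\Theta_F$ contributes $-\m[FG(h_0Y'(0)+h_\infty Y'(\infty))]$.
\end{itemize}
Hence $\m[G(YF+b_YF)]=0$, where $b_Y=\frac c2\dot\omega_Y-h_0Y'(0)-h_\infty Y'(\infty)$. The function $G$ is no longer differentiated, so that
\begin{equation}\label{eq:inf}
\mu_\g[YF+b_YF]=0
\end{equation}
for almost every past in $\mathcal W$. Countably many pairs $(N,\mathcal W)$ cover all marked loops. The left-hand side of \eqref{eq:inf} is continuous, for the $C^\infty$ topology, in $Y$ and in the data that define $F$. Thus, for almost every past, each admissible chord has a neighborhood in which \eqref{eq:inf} holds for all $F$ and $Y$ at once.

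Let $\Phi_t$ be a smooth family of real conformal maps, defined near an admissible chord, fixing $0$ and $\infty$, and with $\Phi_0$ the identity. Let $Y_t$ be its velocity, and let $\mu^t=\mu_\g(\Phi_t\,\cdot)$. For small $t$, apply \eqref{eq:inf} to $F\circ\Phi_t^{-1}$. This gives $\frac d{dt}\mu^t[F]=\mu^t[(b_{Y_t}\circ\Phi_t)F]$. As the functions $F$ determine measures, $\mu^t$ solves a linear equation with bounded coefficient in the space of finite measures on a neighborhood of the chord. Its solution is
$$
\mu_\g(\Phi_t\,d\te)=\Phi_t'(0)^{-h_0}\Phi_t'(\infty)^{-h_\infty}e^{\frac c2\omega(\Phi_t,\te)}\mu_\g(d\te).
$$
By composition, this formula holds for as long as the chord remains admissible.

We apply it, in the uniformizing coordinate of $U$, to the dilations and to the maps $z+t/(z-1)+t$ for $t\in[0,1/4]$. This yields \eqref{eq:dil} and \eqref{eq:hull}.
\end{proof}

\subsection{From dilations to SLE}

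Let $\eta$ be a chord of $\H$, parametrized by half-plane capacity time $u\in[0,u_\infty)$. Here $u_\infty$ may be finite. Let $W$ be its driving function and $g_u$ its Loewner maps, and write $\eta^u=g_u(\eta[u,u_\infty))-W_u$. We denote by $\oplus$ the concatenation of driving functions, so that $\eta=\eta[0,u]\oplus\eta^u$.

If an initial arc $\alpha$ has diameter $\e$, its Loewner map moves points by $O(\e)$. Hence
\begin{equation}\label{eq:close}
\text{the Hausdorff distance between }\alpha\oplus\eta\text{ and }\eta\text{ is }O(\diam\alpha).
\end{equation}
Moreover, $\eta\mapsto\alpha\oplus\eta$ is continuous for each fixed simple $\alpha$.

Let $\mu=\mu_{\g,U}$, with $U$ taken in a countable family of channels. Consider $\n=\mu(d\eta)\,du$ as a measure on pairs $(\alpha,\eta^u)$, where $\alpha=\eta[0,u]$. We also write $\alpha$ for the corresponding extension of $\g$.

On the left-hand side of the sliding identity \eqref{eq:slide}, the conditional measure of the future of $\g'$ is $\mu_{\g'}$. The density between $dt'$ and $du$ is a function of $\alpha$. The weight that defines $\mu_{\g,U}$ is the product of a function of $\alpha$ and of the weight that defines $\mu_{\g\cup\alpha,U\sm\alpha}$. Therefore, for almost every past, the conditional measure of $\eta^u$ given $\alpha$ is proportional to $\mu_{\g\cup\alpha,U\sm\alpha}$. By \eqref{eq:dil},
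\begin{equation}\label{eq:dilu}
\n[X(\alpha,\lambda\eta^u)]=\n[\lambda^{\delta(\g\cup\alpha)}X(\alpha,\eta^u)] .
\end{equation}

\begin{lem}\label{lem:const}
For $\nu$-almost every loop, $\delta$ is almost everywhere constant on the marks of a given orientation. It changes sign when the mark is reversed.
\end{lem}

\begin{proof}
The second claim holds because $\m$ is invariant under reversal, and \eqref{eq:dil} characterizes $\delta$.

By \eqref{eq:dil}, we have $\n[X(\lambda\alpha,\lambda\eta^u)]=\lambda^{\delta(\g)-2}\n[X]$. Combining this with \eqref{eq:dilu} gives
$$
\n\big[\lambda^{\delta(\g\cup\alpha)-\delta(\g)}\,\ind_{\diam\alpha\leq L}\,\ind_{\eta^u\in\mathcal B}\big]=\lambda^{-2}\,\n\big(\diam\alpha\leq\lambda L,\ \eta^u\in\mathcal B\big).
$$
Let $\mathcal B$ be a ball such that the ball $2\mathcal B$ of twice the radius has finite $\mu$-measure. The event on the right forces $u\leq(\lambda L)^2$. For small $\lambda$, it also forces $\eta\in2\mathcal B$, by \eqref{eq:close}. The right-hand side thus stays bounded as $\lambda\to0$. Countably many such balls cover all chords, so $\delta(\g\cup\alpha)\geq\delta(\g)$ almost everywhere.

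So $\delta$ does not decrease when $a$ moves forward along the loop. By reversal, it does not decrease when $b$ moves forward either. As coordinates for $a$ and $b$, use two measures on $\ell$ in the classes of $d_at$ and $d_bt$. The cylinder of marks then lifts to the region of the plane between two increasing graphs. On this region, $\delta$ is periodic, and non-decreasing almost everywhere in each coordinate. Any point can be joined to a translate of any other by an increasing path inside the region. After mollifying $\arctan\delta$, this shows that $\delta$ is constant.
\end{proof}

On $\{u_\infty>u\}$, define $T_{u,\lambda}\eta=\eta[0,u]\oplus\lambda\eta^u$. By \eqref{eq:dil}, \eqref{eq:dilu} and Lemma \ref{lem:const}, the measures $\mu_{\g,U}$ satisfy the assumption of the next lemma. In it, $\SLE_\k$ denotes the law in $\H$, and $\SLE_0$ is the point mass on the imaginary axis.

\begin{lem}\label{lem:schramm}
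Let $\mu$ be a non-zero locally finite measure on the chords of $\H$, and let $\delta\in\R$. Assume that for $u=0$ and for almost every $u>0$,
$$
\mu[X\circ T_{u,\lambda};u_\infty>u]=\lambda^\delta\mu[X;u_\infty>u]\qquad\text{for all }\lambda>0\text{ and }X\geq0 .
$$
Then $\delta\geq0$. If $\delta=0$, then $\mu=\int\SLE_\k\,\rho(d\k)$ for a $\s$-finite measure $\rho$ on $[0,4]$.
\end{lem}

\begin{proof}
In the first two steps, $X\geq0$ is continuous. This is enough to compare measures, by local finiteness.

\emph{Step 1: all times.} Approximate a given $u$ from above by times at which the assumption holds. By \eqref{eq:close} and Fatou's lemma, we get the inequality $\leq$ at time $u$. As $T_{u,1/\lambda}$ is the inverse of $T_{u,\lambda}$, equality holds.

\emph{Step 2: deleting a time interval.} Let $u<v$ and $v_\lambda=u+\lambda^2(v-u)$. The map $C_\lambda=T_{v_\lambda,1/\lambda}\circ T_{u,\lambda}$ rescales the piece of the driving function that lies between $u$ and $v$. It sends the restriction of $\mu$ to $\{u_\infty>v\}$ to its restriction to $\{u_\infty>v_\lambda\}$. Set $D_{u,v}\eta=\eta[0,u]\oplus\eta^v$. As $\lambda\to0$, we have $C_\lambda\eta\to D_{u,v}\eta$. By Fatou's lemma,
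$$
\mu[X\circ D_{u,v};u_\infty>v]\leq\mu[X;u_\infty>u].
$$
On the other hand, $D_{u,v}=D_{u,v_\lambda}\circ C_\lambda$, so the left-hand side equals $\mu[X\circ D_{u,v_\lambda};u_\infty>v_\lambda]$. Since $D_{u,v_\lambda}\eta\to\eta$, Fatou's lemma also gives the reverse inequality. Deleting a time interval thus preserves $\mu$.

\emph{Step 3: the driving function.} Let $F\geq0$ be measurable, with $\mu[F]=1$. Let $\mathbf Q_u$ be the law of $W|_{[0,u]}$ under $F(\eta^u)\ind_{u_\infty>u}\,\mu$. By Step 2, these are consistent probability measures. They define a law $\mathbf Q$ on continuous functions on $\R_+$, which is invariant under the deletion of time intervals.

By Ryll-Nardzewski's theorem, $W$ has exchangeable increments under $\mathbf Q$. Being continuous, it is of the form $u\mapsto\varrho u+\sqrt\k B_u$, where $B$ is a Brownian motion independent of the random pair $(\varrho,\k)$ (\cite{Ka}, Chapter 1). The maps $C_\lambda$ with $u=0$ show that $\mathbf Q$ is invariant under Brownian scaling, so $\varrho=0$. The curve is simple, so $\k\leq4$.

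Let $\k(\eta)$ be the initial rate of the quadratic variation of $W$. Looking at $\mathbf Q_{2u}$, we see that $\k(\eta)=\k(\eta^u)$ almost everywhere. Since $F$ is arbitrary, we have shown the following. On $\{u_\infty>u\}$, the chord $\eta^u$ is distributed according to $\mu$, and given $\eta^u$, the arc $\eta[0,u]$ is an $\SLE_{\k(\eta^u)}$ run up to time $u$.

\emph{Step 4: zooming in.} Let $F\geq0$ be bounded and Lipschitz, and let $X\in L^1(\mu)$. We claim that
$$
\mu[X(\eta)F(\lambda\eta)]\longrightarrow\mu[X(\eta)\,\SLE_{\k(\eta)}[F]]\qquad\text{as }\lambda\to\infty .
$$
We may assume that $X$ vanishes outside $\{u_\infty>u\}$, and condition on $\eta^u$. Continue $\eta[0,u]$ into a complete SLE curve. This curve agrees with $\eta$ in a neighborhood of $0$, so the spherical Hausdorff distance between their dilates goes to $0$. The claim then follows because Brownian scaling is mixing.

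Letting $X$ increase to $1$, we get
$$
\liminf_{\lambda\to\infty}\lambda^\delta\mu[F]\geq\mu[\SLE_{\k(\eta)}[F]] .
$$
First choose $F$ positive at the imaginary axis, with $\mu[F]<\infty$. Then $\SLE_\k[F]>0$ for all $\k\in[0,4]$, and hence $\delta\geq0$. If $\delta=0$, this choice shows that the distribution $\rho$ of $\k(\eta)$ is $\s$-finite. A general $F$ then gives $\int\SLE_\k\,\rho(d\k)\leq\mu$. The two measures have the same mass on each set $\{\k(\eta)\in I\}$, so they are equal.
\end{proof}

\begin{thm}\label{thm:markov}
If the family is not zero, then $c=c(\k)$ for some $\k\in(0,4]$. Moreover, for each type of marked loops, $\m=\Pi(d\g)\,\mu^\k_\g(d\eta)$ for a $\s$-finite measure $\Pi$ on pasts.
\end{thm}

\begin{proof}
By Lemma \ref{lem:schramm}, $\delta\geq0$ for almost every marked loop. Since $\delta$ changes sign under reversal, it vanishes. So $\mu_{\g,U}=\int\SLE_\k\,\rho(d\k)$.

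The chord $\Phi_A(i\R_+)$ is not an atom of this mixture. By \eqref{eq:hull}, $\rho$ does not charge $0$. The laws $\SLE_\k$ are mutually singular, so we can compare \eqref{eq:hull} with \eqref{eq:restr} for each $\k$. For $\rho$-almost every $\k$, we find that $(c-c(\k))\Lambda_\H(\eta,A)$ is $\SLE_\k$-almost surely constant on $\{\eta\cap A=\emptyset\}$. The function $\Lambda_\H(\eta,A)$ is continuous and not constant, and $\SLE_\k$ has full support. Hence $c=c(\k)$. As $\m\neq0$, some $\rho$ is not zero, and the first claim follows.

Thus $\mu_\g$ is a constant multiple of $\mu_\g^\k$ on each open set $\{\eta\subset U\}$. The constants agree whenever two such sets intersect, since $\mu^\k_\g$ has full support. Homotopic simple arcs are isotopic, so the space of admissible chords is connected. The constant is therefore independent of $U$, and we absorb it in $\varpi$.
\end{proof}

\section{The SLE loop measures}\label{sec:loop}

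In this section $c=c(\k)\leq1$, except in the final proof.

\subsection{The law of the past}

For a measure $\Pi$ on pasts, define
$$
R(\g)=e^{\frac c4\Lambda^*(\g,\s\g)},\qquad\hat\Pi=e^{2t}(\sin\theta)^{4+8/\k}R^{-1}\,\Pi .
$$

\begin{lem}\label{lem:slide}
The measure $\Pi(d\g)\mu^\k_\g(d\eta)$ satisfies the sliding identity \eqref{eq:slide} if and only if
\begin{equation}\label{eq:entrance}
\hat\Pi(d\g')\,dt=\hat\Pi(d\g)\,\hat P_\g(d\alpha)\,dt'
\end{equation}
on extensions $\g'=\g\cup\alpha$ that are disjoint from $\s\g'$. In particular, this condition is the same for the three types.
\end{lem}

\begin{proof}
Write $\eta=\alpha\cup\eta'$, where $\alpha$ is the initial arc up to capacity $t'$. Use the Markov property of $\SLE_U$ in \eqref{eq:defmu}, and compare $U$ with $\Sp\sm\g$ by means of \eqref{eq:local}. For a small neighborhood $O$ of $\alpha$, we get
$$
\mu^\k_\g(d\eta)=\exp\Big(\frac c2\big[\Lambda_{\Sp\sm\g}(\alpha,O^c)-\Lambda_{\Sigma_\g}(\alpha,O^c)\big]\Big)P_\g(d\alpha)\,\mu^\k_{\g'}(d\eta').
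$$
Let $\ind_K$ indicate that a Brownian loop meets $K$. After symmetrization by $\s$, the bracket is the integral of
$$
\tfrac12(\ind_{\g'}+\ind_{\s\g'}-\ind_\g-\ind_{\s\g})-\tfrac12(\ind_{\g'\cup\s\g'}-\ind_{\g\cup\s\g})=\tfrac12(\ind_{\g'}\ind_{\s\g'}-\ind_\g\ind_{\s\g}).
$$
The exponential factor thus equals $R(\g')/R(\g)$. Substitute this in \eqref{eq:slide}, cancel $\mu^\k_{\g'}$, and use the martingale \eqref{eq:mart}.
\end{proof}

Let $\mathcal S=\{|b|<2,\ t<t_0\}$, where $t_0$ is so small that all such arcs are disjoint from their antipodes. The following statement applies to the measures given by Theorem \ref{thm:markov}.

\begin{prop}\label{prop:past}
On $\mathcal S$, the measure $\hat\Pi$ is obtained as follows. Sample $b$ from a finite measure and $t$ from Lebesgue measure, and run a whole-plane $\SLE_\k(\k+2)$ from $b$ up to time $t$.
\end{prop}

\begin{proof}
Consider the arcs of $\mathcal S$ for which $t$ is in a compact interval and $\theta\in[\pi/3,2\pi/3]$. The modulus of $\Sp\sm\g^\s$ is then bounded above and below, and both sides of $\g$ have harmonic measure bounded below. So $\tau$ stays in a compact set. For each $\tau_0$ in this set, choose an admissible chord and a neighborhood $\mathcal N$ as in Proposition \ref{prop:fin}. By \eqref{eq:defmu}, $\mu^\k_\g((\te,\tau)\in\mathcal N)$ is bounded below when $\tau$ is near $\tau_0$. These arcs therefore have finite mass for $\Pi$, and for $\hat\Pi$.

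Under $\hat P_\g$, the angle $\theta$ is in $[\pi/3,2\pi/3]$ at any time beyond the first unit with probability bounded below. Together with \eqref{eq:entrance}, this shows that $\hat\Pi=\hat\Pi_t\,dt$ on $\mathcal S$, where the $\hat\Pi_t$ are finite measures. For almost all $t<t'$, the measure $\hat\Pi_{t'}$ is obtained from $\hat\Pi_t$ by running $\hat P$. Let $t\to-\infty$. By uniform ergodicity, the driving process is the stationary one, conditionally on $b$.
\end{proof}

\begin{thm}\label{thm:uniq}
Two non-zero M\"obius families of central charge $c$ are proportional. The same holds for annular families.
\end{thm}

\begin{proof}
Fix a type, and let $\Pi_1$ and $\Pi_2$ be the two measures on pasts. By Proposition \ref{prop:past}, the density of $\Pi_1$ with respect to $\Pi_1+\Pi_2$ on $\mathcal S$ is a function of $b$ alone. Both measures are invariant under rotations of the sphere, so this function is almost everywhere constant. Using rotations again, we see that $\Pi_1$ and $\Pi_2$ are proportional on all arcs of small enough diameter. Every loop carries a positive mass of such marks. By Theorem \ref{thm:markov}, the two measures on loops are proportional.
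\end{proof}

\subsection{Total masses}

\begin{lem}\label{lem:lawler}
For each type, the total mass of $\mu^\k_\g$ is bounded as long as the modulus of $\Sp\sm\g^\s$ stays in a compact subset of $(0,\infty)$.
\end{lem}

\begin{proof}
Compare \eqref{eq:defmu} with \eqref{eq:restr} in the covering half-plane. This gives
$$
\mu^\k_\g(d\te)=H_\H^h\,e^{\frac c2(I(\te)-M(\te))}\,\ind_{\te\text{ admissible}}\,\SLE_\k(d\te).
$$
The term $M\geq0$ comes from the non-contractible Brownian loops of the annulus $\Sp\sm\g^\s$, whose total mass is finite and bounded (see \cite{La2}). The term $I$ is the integral of $(n-1)_+$ over the Brownian loops of $\H$ modulo the deck group, where $n$ is the number of translates of $\te$ that the loop meets.

The factor $H_\H$ is the ratio of the Poisson kernel of the covering to that of $\Sp\sm\g$. We evaluate both in the flat coordinate of the annulus. The kernel of $\Sp\sm\g$ is at least that of the annulus between $a$ and $b$. The latter is bounded below, and it dominates the kernel of the covering for two-sided types. For the one-sided type, the kernel of the covering joins opposite sides of a strip, and is bounded. So $H_\H$ is bounded.

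As $h>0$, we are done if $c\leq0$. For $c>0$, we show that $\SLE_\k[e^{cI/2};\te\text{ admissible}]\leq1$.

For a hull $A$ that avoids $\te[0,u]$, let $r(u,A)\in(0,1]$ be the ratio of the Poisson kernels of $\H\sm(\te[0,u]\cup A)$ and $\H\sm\te[0,u]$, from the tip to $\infty$. It decreases when $A$ grows. By \eqref{eq:restr},
$$
r(u,A)^h\,e^{\frac c2\Lambda_\H(\te[0,u],A)}\,\ind_{\te[0,u]\cap A=\emptyset}
$$
is a martingale, and $r(u,A)\to1$ as $u\to\infty$ if $\te$ avoids $A$.

Let $A_u$ be the closure of the union of the other translates of $\te[0,u]$, and let $u_j=j\e$. We apply the martingale on $[u_j,u_{j+1}]$ with the frozen hull $A_{u_j}$, and then enlarge the hull. This shows that
$$
r(u_j,A_{u_j})^h\exp\Big(\frac c2\sum_{i<j}\Lambda_{\H\sm\te[0,u_i]}(\te[u_i,u_{i+1}],A_{u_i})\Big)\ind_{\te[0,u_j]\cap A_{u_j}=\emptyset}
$$
is a supermartingale, started from $1$. If $\te$ is admissible, the first factor goes to $1$ as $j\to\infty$.

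For a Brownian loop, let $T_k$ be the first time at which the $k$-th translate of $\te$ meets it. As $\e\to0$, the lower limit of the full sum is at least the mass of the loops with $\min_{k\neq0}T_k<T_0<\infty$. Given $T_0$, the loop is a Brownian bubble at $\te(T_0)$ \cite{LW}, so it almost surely avoids the translates of this point. The finite times $T_k$ are thus distinct for almost every loop, and this mass equals $I$. We conclude by Fatou's lemma.
\end{proof}

\begin{thm}\label{thm:mass}
Let $\nu$ be a rotation invariant measure on lifted loops, whose marked measure is $\Pi\mu^\k$ for a given type, with $\Pi$ as in Proposition \ref{prop:past}. Then the loops of diameter at least $\e$ have finite $\nu$-mass, for each $\e>0$. In particular, this holds for the measure associated with any annular or M\"obius family.
\end{thm}

\begin{proof}
By rotation invariance, it is enough to consider loops that contain a point $z$ of the unit disc. Fix a small $r$, depending on $\e$. Along such a loop, take points $b_1<b_2<z<a_1<a_2$ such that the arcs $[b_1,z]$ and $[z,a_2]$ have diameter $r$, and $t(\g_{b_2,a_1})$ equals a given number $t_1$. The mass of the rectangle $[b_1,b_2]\times[a_1,a_2]$ for the measure $\sin^2\theta\,m_\ell=-d_ad_bt$ is
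$$
t(\g_{b_1,a_1})+t(\g_{b_2,a_2})-t(\g_{b_1,a_2})-t(\g_{b_2,a_1})\geq2\log(r/4)-\log(2r)-t_1 .
$$
This is at least $1$ if $t_1$ is negative enough. All the marks in the rectangle lie in $\mathcal S_1=\mathcal S\cap\{t\geq t_1\}$. By Lemma \ref{lem:lawler}, the mass we want to bound is at most
$$
C\int_{\mathcal S_1}\sin^2\theta\,d\Pi\leq C'\int_{\mathcal S_1}(\sin\theta)^{-2-8/\k}\,d\hat\Pi .
$$
This is finite by Proposition \ref{prop:past}, since the stationary density of $\theta$ is proportional to $(\sin\theta)^{2+8/\k}$.
\end{proof}

One-sided loops contain antipodal points, so their total mass is finite.

\subsection{Building the one-sided measure}

We use the following known result: for each $c\leq1$, the SLE loop measure defines a non-zero annular family. The construction and the covariance are in \cite{Zh3}, Sections 4 and 5; for local finiteness, see \cite{BJ1}, Theorem 1.3.

\begin{thm}\label{thm:exist}
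For each $c\leq1$, there is a non-zero M\"obius family of central charge $c$.
\end{thm}

\begin{proof}
Apply Theorem \ref{thm:markov} to the SLE loop measure. Let $\Pi$ be the sum of the measures on pasts for the left and the right types, seen as a measure on oriented arcs. Define
$$
\m^1=\Pi(d\g)\,\mu^\k_\g(d\eta),\qquad\text{with }\mu^\k_\g\text{ of one-sided type.}
$$
We check that $\m^1$ is the marked measure of a M\"obius family.

\emph{Covariance.} Let $\Psi$ be equivariant and univalent near $\ell^\s$. For each type, \eqref{eq:defmu} and the conformal invariance of Brownian loops give
$$
\mu^\k_{\Psi\g}(\Psi\,d\eta)=J(\Psi,\g)^{-h}\,e^{\frac c2(\Omega(\Psi,\ell)-\Omega(\Psi,\g))}\mu^\k_\g(d\eta).
$$
If $\Psi$ is only defined near $\g^\s$, there is still a positive mass of two-sided futures of each type that stay in a disc around $\g$ where $\Psi$ is defined. So \eqref{eq:covm} for the SLE loop measure implies
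$$
\Pi(\Psi\,d\g)=J(\Psi,\g)^{2+h}\,e^{\frac c2\Omega(\Psi,\g)}\,\Pi(d\g)
$$
for all such maps. Multiplying the two formulas, we see that $\m^1$ satisfies \eqref{eq:covm}.

\emph{Sliding and reversal.} By Lemma \ref{lem:slide}, $\m^1$ satisfies \eqref{eq:slide}. Since it is rotation invariant, this holds for any position of $\infty$. Reversing the mark exchanges the two-sided types. By the reversibility of SLE, $\Pi$ is invariant under reversal, and then so is $\m^1$. In particular, the sliding identity also holds at the end $b$.

\emph{Removing the mark.} Disintegrate $\m^1$ with respect to the loop, and let $n_\ell$ be the conditional measure on marks. On a small rectangle of marks, we have $m_\ell=f(b,a)\,m_1(db)m_2(da)$ with $f$ continuous and positive. Put $\tilde n=n_\ell/f$. The sliding identity at $a$ says that
$$
\tilde n(db,da)\,m_2(da')=\tilde n(db,da')\,m_2(da)
$$
for $a<a'$. By symmetry, and as $m_2$ has no atoms, it holds for all $(a,a')$. Hence $\tilde n$ is the product of a measure in $b$ with $m_2$. By the identity at $b$, it is also the product of $m_1$ with a measure in $a$. So $n_\ell$ is locally a constant multiple of $m_\ell$. The cylinder of marks is connected, and reversal exchanges the two orientations, so the constant depends only on $\ell$.

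We have shown that $\m^1=\nu^1(d\ell)\,m_\ell(d\g)$ for a non-zero measure $\nu^1$ on one-sided loops. It satisfies \eqref{eq:cov}, because $\m^1$ satisfies \eqref{eq:covm}. It is finite by Theorem \ref{thm:mass}. It therefore defines a M\"obius family.
\end{proof}

\subsection{From bands to surfaces}

\begin{thmD}
For $c>1$, every $c$-lcc loop measure is zero. For $c\leq1$, the $c$-lcc loop measures are the non-negative combinations of a measure $\lambda^1$ on one-sided loops and a measure $\lambda^2$ on two-sided loops.
\end{thmD}

\begin{proof}
The simple loops of a surface are covered by the core loops of countably many embedded bands. A $c$-lcc loop measure is thus determined by its annular family and its M\"obius family, and on Riemann surfaces by its annular family alone. If $c>1$, both families vanish by Theorem \ref{thm:markov}. If $c\leq1$, each of them is unique up to a constant by Theorem \ref{thm:uniq}.

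Conversely, let $c\leq1$. Take the annular family of the SLE loop measure, and the M\"obius family of Theorem \ref{thm:exist}. The mirror image of the annular family is a multiple of it, by a constant whose square is $1$. So this family is also covariant under antiholomorphic embeddings.

Two bands that share a core loop contain a smaller band around it. Each of the two families therefore glues into a collection of measures on all conformal surfaces, with values in the $c$-th power of the determinant line bundle, and compatible with embeddings. We call these collections $\lambda^1$ and $\lambda^2$.

It remains to check local finiteness. The loops that are close to a given one need not be core loops of a common band. However, they lie in a compact subset of a band, and their diameters are bounded below. Embed this band in $\RP$. The change of trivialization is bounded on these loops, so their mass is finite by Theorem \ref{thm:mass}.
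\end{proof}

\end{document}
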